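\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\foX}{\mathfrak{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Functions on formal-analytic surfaces]{How many functions live on a
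pseudoconvex formal-analytic arithmetic surface?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G40, 13J05, 30F99, 32E10}

\begin{abstract}
Bost and Charles conjectured that the regular functions on a formal-analytic
arithmetic surface with negative normal bundle have the cardinality of the
continuum. I prove this, together with its converse. The surface may have
several horizontal and vertical curves, in which case the criterion is that
their intersection matrix be negative definite. The intersection form also
governs the number of jets of bounded functions, and the ring of regular
functions turns out to be noetherian.
\end{abstract}

\maketitle

%===========================================================
\section*{Introduction}

A formal-analytic arithmetic surface arises by gluing a formal scheme, such as
$\Spf\ZZ[[X]]$, to a compact Riemann surface $V$ with boundary. Its regular
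functions are the integral power series that, after a prescribed formal change
of variable, extend holomorphically over $V$. These surfaces were introduced by
Bost \cite{Bost} and studied by Bost and Charles \cite{BC}, and they underlie
the holonomy theorem of Calegari, Dimitrov and Tang \cite{CDT}. Their basic
invariant is the Arakelov degree of a normal bundle. If this degree is positive,
the surface is called \emph{pseudoconcave}, and Bost and Charles proved that the
ring of regular functions is finitely generated.

What should one expect in the \emph{pseudoconvex} case, where the degree is
negative? By Grauert's criterion \cite{Grauert}, a negative definite curve in a
complex surface can be contracted, so its small neighborhoods carry plenty of
functions. Accordingly, Bost and Charles conjectured that the ring of regular
functions has the cardinality of the continuum; I take this formulation from
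Goodman \cite{Goodman}. Since the gluing map may be a divergent series, it is
not clear at the outset that there is any nonconstant function.

If $V$ is a disc, one can produce functions by rounding off one Taylor
coefficient after another, and I claim no novelty for this case. For a disc with
linear gluing map, Harbater \cite{Harbater} showed that the ring is noetherian,
regular and factorial; see \cite{LP} for noetherianity in several variables. For
general $V$, the closest result is Goodman's. He deduced the conjecture over
$\ZZ$ from two hypotheses: the existence of one nonconstant monic regular
function, and a conjecture in complex analysis. The latter does not hold in
general (Remark \ref{goodman}).

In this paper, we prove the conjecture of Bost and Charles over every number
field, for every $V$ and every gluing map. We work with the larger class of
regular surfaces proposed in the introduction to \cite{BC}, which may have
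several horizontal and vertical curves. The outcome is an arithmetic version of
Grauert's criterion: there is a continuum of regular functions if the
intersection matrix is negative definite, and there are only countably many
otherwise (Theorem \ref{criterion}). In the first case we also count the jets of
bounded functions (Theorem \ref{volume}) and extend Harbater's structure theorem
(Theorem \ref{noetherian}).

The proof combines three classical devices. We filter by cycles that grow one
curve at a time, as in the theory of surface singularities \cite{Artin, Laufer}.
We round off leading coefficients, as in the Fekete--Szeg\H{o} theorem \cite{FS}
and its extensions by Cantor \cite{Cantor} and Rumely \cite{Rumely}, where
negative definite matrices of Green functions already occur. The rounding errors
are absorbed by functions that we build from multivalued functions with
single-valued modulus, following Widom \cite{Widom}.

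Section 1 introduces the intersection matrix and shows that its negativity is
necessary. Section 2 provides one analytic and one arithmetic estimate. In
Section 3 we solve the additive Cousin problem and obtain the criterion. Jets
are counted in Section 4. The final section describes the ring of regular
functions and returns to the smooth surfaces of Bost and Charles.

%===========================================================
\section{Intersection numbers}

A \emph{formal-analytic arithmetic surface} $\shV$ consists of a formal part, an
analytic part, and a gluing map.

The formal part is a noetherian formal scheme $\foX$, locally the formal
spectrum of a regular ring whose maximal ideals have height two. Its reduced
scheme of definition $C$ is required to be proper over $\ZZ$ and of pure
dimension one. The irreducible components $C_1,\ldots,C_r$ of $C$ are then
Cartier divisors on $\foX$. Each is either \emph{vertical}, that is, a
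projective curve over some $\FF_p$, or \emph{horizontal}, that is, the spectrum
of an order in a number field. A \emph{cycle} is a divisor $D=\sum n_iC_i$.
Effective cycles are proper schemes over $\ZZ$, and we set
$$
B=H^0(\foX,\O_\foX),\qquad F=\varprojlim_D\,(H^0(D,\O_D)\otimes\RR).
$$
Write $S=C(\CC)$ and $S_i=C_i(\CC)$. The ring $F\otimes_\RR\CC$ is a product of
copies of $\CC[[z]]$ indexed by $S$.

The analytic part is a compact, smoothly bounded domain $V$ in a Riemann surface
$V^+$ without compact components, together with an antiholomorphic involution of
$V^+$ preserving $V$. We allow $V$ to be disconnected, and we may shrink $V^+$
at will. Objects invariant under the involution are called \emph{real}. Let $H$
be the ring of real holomorphic functions defined near $V$, and $\|\cdot\|$ the
supremum norm on $V$.

The gluing map is an embedding of $S$ into the interior $V^\circ$, together with
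an isomorphism $F\otimes_\RR\CC\simeq\prod_{s\in S}\widehat{\O}_{V,s}$ that
matches the factors. Both have to be compatible with conjugation. The ring $A$
of \emph{regular functions} on $\shV$ consists of the pairs in $B\times H$ with
the same image in $F$.

Call two curves $C_i\neq C_j$ \emph{adjacent} if they intersect, or if some
component of $V$ meets both $S_i$ and $S_j$. We always assume that $\shV$ is
connected, in the following sense: $S$ is nonempty and meets each component of
$V$, and the adjacency graph is connected. By the identity principle on $\foX$
and on $V$, the maps $B\to F$ and $H\to F$ are injective, so that
$$
A=B\cap H\subset F.
$$
If $f\in A$ vanishes to infinite order along some $C_i$, it does so along each
adjacent curve. Hence a nonzero $f\in A$ has finite order along each $C_i$ and
finitely many zeros on $V$. In particular, $A$ is a domain.

Let $g_s$ be the Green function of $V$ with pole at $s\in S$. It is harmonic on
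$V^\circ-\{s\}$, vanishes on $\partial V$, and equals $-\log|z|+O(1)$ in a
coordinate centered at $s$. For a cycle $D=\sum n_iC_i$, we define a continuous
hermitian metric on the line bundle $\O(-D)$ over $V$ by
$$
|f|_D=|f|\,e^{g_D},\qquad g_D=\sum_i\sum_{s\in S_i}n_ig_s.
$$
For each holomorphic section $f$ of $\O(-D)$ near $V$, the maximum principle
gives
\begin{equation}
\label{schwarz}
|f|_D\leq\|f\|.
\end{equation}

Now set $M=H^0(C_i,\O(-D)|_{C_i})$. If $C_i=\Spec R$ is horizontal, the
restriction $\O(-D)|_{C_i}$ has the Arakelov degree
$$
\log\#(M/R\mu)-\sum_{s\in S_i}\log|\mu|_D(s),
$$
where $\mu\in M$ is any nonzero element. If $C_i$ is vertical over $\FF_p$, its
Arakelov degree is by definition $\log p$ times its degree over $\FF_p$. In both
cases, we define $D\cdot C_i$ as minus this number. For $i\neq j$, the canonical
section of $\O(C_j)$ shows that
$$
C_j\cdot C_i=\log\#H^0(\O_{C_i\cap C_j})+\sum_{s\in S_i}\sum_{t\in S_j}g_t(s).
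$$
So the matrix $(C_i\cdot C_j)$ is symmetric. Its off-diagonal entries are
nonnegative, and positive precisely for adjacent curves. We call $\shV$
\emph{pseudoconvex} if this matrix is negative definite. The next fact is
familiar from surface singularities.

\begin{lemma}
\label{cycle}
If some effective cycle $Z$ satisfies $Z\cdot C_i\leq 0$ for all $i$, with at
least one strict inequality, then $\shV$ is pseudoconvex and $Z\geq C$.
Conversely, on a pseudoconvex surface there is an effective cycle with
$Z\cdot C_i<0$ for all $i$.
\end{lemma}

\begin{proof}
Write $Z=\sum z_iC_i$. Clearly $Z\neq0$. A curve outside the support of $Z$ and
adjacent to it would have $Z\cdot C_i>0$, so all $z_i>0$. For real $x_i$, we
have
$$
\Bigl(\sum x_iz_iC_i\Bigr)^2=\sum_i x_i^2z_i(Z\cdot C_i)
-\sum_{i<j}z_iz_j(C_i\cdot C_j)(x_i-x_j)^2,
$$
which is negative unless all $x_i$ vanish.

For the converse, solve $Z\cdot C_i=-1$ with real coefficients, and let
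$Z=Z_+-Z_-$ be the decomposition into positive and negative parts. Then
$0\geq Z\cdot Z_-\geq -Z_-^2$, so $Z_-=0$. Approximate the coefficients by
positive rational numbers and clear denominators.
\end{proof}

\begin{proposition}
\label{necessary}
If there is a nonzero $f\in A$ with $\|f\|<1$, then $\shV$ is pseudoconvex.
\end{proposition}

\begin{proof}
Let $z_i$ be the order of $f$ along $C_i$, and $Z=\sum z_iC_i$. Then $f$ induces
a nonzero section of $\O(-Z)|_{C_i}$ for each $i$. For vertical curves, this
gives $Z\cdot C_i\leq 0$. For horizontal curves, (\ref{schwarz}) gives
$Z\cdot C_i\leq\#S_i\cdot\log\|f\|<0$. Now apply Lemma \ref{cycle}.
\end{proof}

Regular functions have to extend beyond $\partial V$, so we need some room.
Choose a real smooth function $\rho$ on $V^+$ with $V=\{\rho\leq 0\}$ and
$d\rho\neq 0$ on $\partial V$. For small $\epsilon>0$, we call
$W=\{\rho\leq\epsilon\}$ an \emph{enlargement} of $V$. Replacing $V$ by $W$
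yields another formal-analytic surface.

\begin{lemma}
\label{enlargement}
As $\epsilon\to 0$, the intersection numbers for $W$ tend to those for $V$.
\end{lemma}

\begin{proof}
Let $g_s^\epsilon$ be the Green function of $W$. Choose $\eta>0$ small and
$\lambda>0$ large, so that the collar $\{|\rho|\leq\eta\}$ misses $S$ and
$e^{\lambda\rho}$ is subharmonic on it. For $\epsilon\leq\eta$ we have
$g_s^\epsilon\leq g_s^\eta\leq a$ on $\{\rho=-\eta\}$, for some constant $a$.
By the maximum principle,
$$
0\leq g_s^\epsilon\leq
a\,\frac{e^{\lambda\epsilon}-e^{\lambda\rho}}{1-e^{-\lambda\eta}}
\qquad\text{on $\{-\eta\leq\rho\leq\epsilon\}$.}
$$
Thus the harmonic function $g_s^\epsilon-g_s$ tends to zero uniformly on
$\partial V$, hence on $V$.
\end{proof}

%===========================================================
\section{Small sections}

We shall use the following facts about open Riemann surfaces; see
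\cite{Forster}, Chapter 3. Holomorphic vector bundles are trivial, surjections
between them split, and finitely many jets of a section can be prescribed. By
averaging, splittings and interpolating sections can be chosen real if the data
are real. Moreover, by the theorem of Behnke and Stein, each homomorphism from
the first homology group to $\CC$ is the period map of a holomorphic 1-form.

The point of the first lemma is that the constant does not depend on $D$.

\begin{lemma}
\label{frame}
There is a constant $a\geq 1$ such that, for each cycle $D$, the line bundle
$\O(-D)$ has a holomorphic section $e_D$ over $V^\circ$ with
$a^{-1}\leq|e_D|_D\leq a$.
\end{lemma}

\begin{proof}
We treat each component of $V$ separately. Choose an open neighborhood $U$ that
deformation retracts onto it, a basis $\gamma_1,\ldots,\gamma_n$ of
$H_1(U,\ZZ)$, and holomorphic 1-forms $\omega_j$ on $U$ with
$\int_{\gamma_k}\omega_j=\delta_{jk}$. Fix multivalued primitives $\Omega_j$.
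Since the periods are real, $\operatorname{Im}\Omega_j$ is a single-valued
harmonic function on $U$. It is bounded on our component of $V$.

Let $g_D^*$ be a multivalued harmonic conjugate of $g_D$ on $V^\circ-S$. Near a
point of $S_i$, each branch of $e=\exp(-g_D-\sqrt{-1}\,g_D^*)$ is $z^{n_i}$
times a holomorphic unit. So $e$ is a multivalued section of $\O(-D)$ over
$V^\circ$ with $|e|_D=1$. Along $\gamma_j$, it gets multiplied by
$\exp(2\pi\sqrt{-1}\,t_j)$ for some $0\leq t_j<1$. Therefore
$$
e_D=e\cdot\exp\Bigl(-2\pi\sqrt{-1}\sum t_j\Omega_j\Bigr)
$$
is single-valued, and $\log|e_D|_D=2\pi\sum t_j\operatorname{Im}\Omega_j$ is
bounded independently of $D$.
\end{proof}

The second lemma is standard geometry of numbers. Let $R$ be an order in a
number field of degree $d$. Let $M$ be an invertible $R$-module, with
conjugation invariant norms at the $d$ complex embeddings, and of Arakelov
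degree $\delta$. Write $|\cdot|$ for the maximum of these norms on
$M\otimes\RR$, and $N(t)$ for the number of $\mu\in M$ with $|\mu|\leq t$.

\begin{lemma}
\label{minkowski}
There is a constant $a\geq 1$, depending only on $R$, such that $M$ contains an
element $\mu\neq 0$ with $|\mu|\leq ae^{-\delta/d}$, and
$$
a^{-1}t^de^\delta\leq N(t)\leq a(1+t^de^\delta)\qquad\text{for all $t>0$.}
$$
\end{lemma}

\begin{proof}
Identify $R\otimes\RR$ with $M\otimes\RR$ by means of a nonzero element of $M$.
This shows that the volume of the ball of radius $t$, divided by the covolume of
$M$, equals $\kappa t^de^\delta$, where $\kappa$ depends only on $R$. So the
element $\mu$ exists by Minkowski's theorem. By the pigeonhole principle, some
translate of the ball of radius $t/2$ contains at least $\kappa(t/2)^de^\delta$
lattice points. Subtracting one of them from all gives the lower bound.

For the upper bound, we may assume that there is some $\mu\neq 0$ with
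$|\mu|\leq t$. Then the lattice $R\mu$, and hence $M$, has a fundamental domain
inside the ball of radius $a't$, where $a'$ depends only on $R$. Its translates
by our $N(t)$ points are disjoint and lie in the ball of radius $(1+a')t$.
\end{proof}

%===========================================================
\section{The Cousin problem}
\label{cousin section}

A \emph{vector bundle} $E$ on $\shV$ consists of a locally free sheaf $\shE$ of
finite rank on $\foX$, a holomorphic vector bundle $E^\an$ near $V$ with a real
structure, and an isomorphism of $F$-modules between
$$
E_F=\varprojlim_D\,(H^0(D,\shE|_D)\otimes\RR)
$$
and the real part of the product of the completed stalks of $E^\an$ along $S$.
Write $E_B=H^0(\foX,\shE)$, and $E_H$ for the real sections of $E^\an$ near $V$.
Both are contained in $E_F$, and the global sections of $E$ are the elements of
$E_B\cap E_H$. The corresponding groups for the twist $E(-D)$ are denoted
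$E_B(-D)$, $E_H(-D)$ and $E_F(-D)$.

Assume that $\shV$ is pseudoconvex, and fix a vector bundle $E$ and an effective
cycle $Z$ with $Z\cdot C_i<0$ for all $i$. By Lemma \ref{enlargement}, these
inequalities persist for all small enlargements $W$. Fix one near which $E^\an$
is defined, and choose a real hermitian metric on $E^\an$. In the construction
that follows, the metrics $|\cdot|_D$ and the intersection numbers refer to $W$,
and $\|\cdot\|_W$ is the supremum norm over $W^\circ$ on sections of $E^\an$.

Write $Z=C_{i(0)}+\ldots+C_{i(\ell-1)}$, extend the sequence $i(k)$ with period
$\ell$, and put
$$
D_k=C_{i(0)}+\ldots+C_{i(k-1)},\qquad
M_k=H^0(C_{i(k)},\O(-D_k)|_{C_{i(k)}}).
$$
Then $D_{m\ell}=mZ$, and the Arakelov degree of $\O(-D_k)|_{C_{i(k)}}$ is
\begin{equation}
\label{degrees}
\delta_k=-D_k\cdot C_{i(k)}=-\lfloor k/\ell\rfloor\,Z\cdot C_{i(k)}+O(1).
\end{equation}
In particular, it grows linearly in $k$. Set
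$\Lambda_k=H^0(C_{i(k)},\shE(-D_k)|_{C_{i(k)}})$. Then
$$
E_F(-D_k)/E_F(-D_{k+1})=\Lambda_k\otimes\RR .
$$
This space is the real part of the sum of the fibers of $E^\an(-D_k)$ at the
points of $S_{i(k)}$. It carries the maximum norm $|\cdot|$, and it vanishes if
$C_{i(k)}$ is vertical.

\begin{lemma}
\label{lifting}
There are constants $k_0$ and $a$ such that the following holds for
$k\geq k_0$.
\begin{enumerate}
\item For each $l>k$, every section of $\shE(-D_k)/\shE(-D_l)$ lifts to
$E_B(-D_k)$.
\item Each $v\in\Lambda_k\otimes\RR$ is the class of some $h\in E_H(-D_k)$ that
is holomorphic on $W^\circ$ and has $\|h\|_W\leq a|v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The obstruction to lifting a section from level $l$ to level $l+1$ lies in
$H^1(C_{i(l)},\shE(-D_l)|_{C_{i(l)}})$. This group vanishes for horizontal
curves, which are affine. On vertical curves $\O(-Z)$ is ample, and $D_l$ is a
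multiple of $Z$ plus one of finitely many cycles. So the group vanishes for all
large $l$ by Serre vanishing. Passing to the limit gives (1).

For (2), fix a linear map $L$ that extends vectors in
$\bigoplus_{s\in S}E^\an|_s$ to holomorphic sections near $W$. Let $e=e_{D_k}$
be the section from Lemma \ref{frame}, applied to $W$. Write
$v_s=w_s\otimes e(s)$ for $s\in S_{i(k)}$, and set $w_s=0$ for the other points
of $S$. The lower bound for $|e|_{D_k}$ gives $|w_s|=O(|v|)$. The upper bound
gives $|e|=O(1)$ on $W^\circ$, because $g_{D_k}\geq 0$. Both estimates are
uniform in $k$. The average of $e\cdot L(w)$ and its conjugate is the desired
section.
\end{proof}

\begin{proposition}
\label{splitting}
There are constants $a$ and $0<\theta<1$ such that each $\varphi\in E_F(-D_k)$
with $k\geq k_0$ can be written as $\varphi=b+h$, where $b\in E_B(-D_k)$, and
$h\in E_H(-D_k)$ is holomorphic on $W^\circ$ with $\|h\|_W\leq a\theta^k$.
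\end{proposition}

\begin{proof}
First, we find such a decomposition modulo $E_F(-D_{k+1})$. If $C_{i(k)}$ is
vertical, take $b=h=0$. Otherwise $\Lambda_k=\Lambda\otimes_R M_k$, where
$C_{i(k)}=\Spec R$ and $\Lambda=H^0(\shE|_{C_{i(k)}})$ is one of finitely many
normed lattices. By Lemma \ref{minkowski} and (\ref{degrees}), there is a
nonzero $\mu\in M_k$ with $|\mu|=O(\theta^k)$, for some $\theta<1$ independent
of $k$. Multiplication by $\mu$ is a bijection
$\Lambda\otimes\RR\to\Lambda_k\otimes\RR$ of norm at most $|\mu|$ that maps
$\Lambda$ into $\Lambda_k$. Hence each vector in $\Lambda_k\otimes\RR$ has
distance $O(\theta^k)$ from $\Lambda_k$. Write the class of $\varphi$ as
$\lambda+v$, with $\lambda\in\Lambda_k$ and $|v|=O(\theta^k)$. Lifting $\lambda$
and $v$ by Lemma \ref{lifting}, we get $b_k\in E_B(-D_k)$ and
$h_k\in E_H(-D_k)$ with
$$
\varphi-b_k-h_k\in E_F(-D_{k+1}),\qquad\|h_k\|_W\leq a'\theta^k.
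$$
The constant $a'$ depends neither on $k$ nor on $\varphi$.

Now repeat this with the remainder, to obtain $b_l$ and $h_l$ for all $l\geq k$.
The series $b=\sum b_l$ converges on $\foX$. The series $h=\sum h_l$ converges
uniformly on $W^\circ$, with $\|h\|_W\leq a'\theta^k/(1-\theta)$. Its Taylor
expansion along $S$ is the sum of the expansions of the $h_l$. Thus
$\varphi-b-h$ lies in each $E_F(-D_l)$, so it vanishes.
\end{proof}

Note that the size of the remainders never enters. This is why divergence of the
gluing map does no harm.

\begin{theorem}
\label{cousin}
If $\shV$ is pseudoconvex, then $E_F=E_B+E_H$ for each vector bundle $E$.
\end{theorem}

\begin{proof}
Interpolation of jets gives $E_F=E_H+E_F(-D_{k_0})$, and Proposition
\ref{splitting} applies to the second summand.
\end{proof}

\begin{corollary}
\label{interpolation}
Suppose $\shV$ is pseudoconvex. Let $D$ be an effective cycle, and $Y$ a real
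effective divisor with finite support in $V-S$. Then the global sections of $E$
surject onto the product of $E_B/E_B(-D)$ and the real sections of $E^\an|_Y$.
\end{corollary}

\begin{proof}
Given $b\in E_B$, choose $h\in E_H$ with $b-h\in E_F(-D)$ and with the desired
restriction to $Y$. Theorem \ref{cousin} for the bundle $E(-D-Y)$ gives
$b-h=b'+h'$, where $b'\in E_B(-D)$ and $h'$ vanishes on $Y$. Then $b-b'=h+h'$
is the required section.
\end{proof}

Now take $E=\O$. Write $A(-D)=A\cap B(-D)$, and call the image of
$f\in A(-D_k)$ in $M_k$ its \emph{leading term}. If $C_{i(k)}$ is vertical, we
agree that $|\mu|=0$ for all $\mu\in M_k$.

\begin{corollary}
\label{leading term}
There is a constant $a$ such that each $\mu\in M_k$ with $k\geq k_0$ is the
leading term of some $f\in A(-D_k)$ that is holomorphic on $W^\circ$ and has
$\|f\|_W\leq a(|\mu|+\theta^k)$.
\end{corollary}

\begin{proof}
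Using Lemma \ref{lifting}, lift $\mu$ to $b\in B(-D_k)$, and lift its image in
$M_k\otimes\RR$ to $h\in H(-D_k)$ with $\|h\|_W=O(|\mu|)$. Then
$b-h\in F(-D_{k+1})$. Decompose $b-h=b'+h'$ as in Proposition \ref{splitting},
and set $f=b-b'=h+h'$.
\end{proof}

We come to the main result.

\begin{theorem}
\label{criterion}
For a formal-analytic arithmetic surface $\shV$ with ring of regular functions
$A$, the following are equivalent:
\begin{enumerate}
\item The intersection matrix $(C_i\cdot C_j)$ is negative definite.
\item The ring $A$ has the cardinality of the continuum.
\item The ring $A$ is uncountable.
\item There is a nonzero $f\in A$ with $\|f\|<1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Take $k\geq\ell$ large with $C_{i(k)}$ horizontal. By Lemma
\ref{minkowski} and (\ref{degrees}), the module $M_k$ contains a nonzero element
whose norm tends to zero as $k$ grows. So Corollary \ref{leading term} yields a
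nonzero $f\in A(-C)$ with $\|f\|_W<1$. For each sequence
$\epsilon_n\in\{0,1\}$, the series $\sum\epsilon_nf^n$ converges on $\foX$ and
uniformly on $W^\circ$, and the two sums agree in $F$. Different sequences give
different elements of $A$, because $f$ has finite positive order along $C_1$.
Since $F$ has the cardinality of the continuum, (2) follows.

Clearly, (2) implies (3). The continuous functions on $V$ form a separable
Banach space, so each uncountable subset contains two elements at distance less
than one. Thus (3) implies (4). Finally, (4) implies (1) by Proposition
\ref{necessary}.
\end{proof}

%===========================================================
\section{Counting jets}

On a resolution of a complex surface singularity, the functions vanishing along
a multiple $mZ$ of an antiample cycle form an ideal of colength about
$-m^2Z^2/2$. Here is the arithmetic counterpart. Intersection numbers refer to
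$V$ again.

\begin{theorem}
\label{volume}
Let $Z$ be an effective cycle with $Z\cdot C_i<0$ for all $i$. Let $\nu(m)$ be
the number of classes in $A/A(-mZ)$ that contain a function with $\|f\|\leq 1$.
Then
$$
\lim_{m\to\infty}\frac{\log\nu(m)}{m^2}=-\frac{Z^2}{2}.
$$
\end{theorem}

\begin{proof}
We keep the cycles $D_k$ and the modules $M_k$ from Section
\ref{cousin section}. Summing (\ref{degrees}) gives
\begin{equation}
\label{sum}
\sum_{k<m\ell}\delta_k=-m^2Z^2/2+O(m).
\end{equation}
This holds for $V$ and for its small enlargements, each with its own
intersection numbers.

For the upper bound, we use the metrics of $V$. Let $\nu_k$ be the number of
classes modulo $A(-D_k)$ that meet the unit ball. Fix a function $f_0$ of the
unit ball in such a class. For any other such function $f$ in this class, the
leading term of $f-f_0$ determines $f$ modulo $A(-D_{k+1})$, and it has norm at
most $2$ by (\ref{schwarz}). The number of elements of $M_k$ with this property
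is $O(1+e^{\delta_k})$. For horizontal curves, this is Lemma \ref{minkowski}.
For vertical curves, it holds because a line bundle $L$ with a nonzero section
has $h^0(L)\leq h^0(\O)+\deg L$. Since the $\delta_k$ are bounded from below, we
get $\log\nu_{k+1}\leq\log\nu_k+\delta_k+O(1)$. By (\ref{sum}),
$$
\log\nu(m)=\log\nu_{m\ell}\leq-m^2Z^2/2+O(m).
$$

For the lower bound, we use the metrics of a small enlargement $W$. With $a$ and
$\theta$ as in Corollary \ref{leading term}, choose $k_1\geq k_0$ so that
$a\sum_{k\geq k_1}\theta^k\leq 1/2$, and set $t=1/(2am\ell)$. For each
$k_1\leq k<m\ell$ and each $\mu\in M_k$ with $|\mu|\leq t$, fix a function
$f_{k,\mu}$ as in that corollary. All sums
$$
\sum_{k_1\leq k<m\ell}f_{k,\mu_k}
$$
lie in the unit ball. Different sequences $(\mu_k)$ give different classes
modulo $A(-mZ)$: if $k$ is the first index at which they differ, the difference
of the sums lies in $A(-D_k)$ and has nonzero leading term. The logarithm of the
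number of choices for $\mu_k$ is at least $\delta_k-O(\log m)$, by Lemma
\ref{minkowski} for horizontal curves, and by Riemann--Roch for vertical curves.
Writing $Z_W^2$ for the self-intersection on $W$, we obtain
$$
\log\nu(m)\geq-m^2Z_W^2/2-O(m\log m).
$$
Divide by $m^2$, let $m\to\infty$, and then shrink $W$ to $V$. Lemma
\ref{enlargement} finishes the proof.
\end{proof}

%===========================================================
\section{The ring of regular functions}

Assume that $\shV$ is pseudoconvex. Being uncountable, the ring $A$ is far from
finitely generated. Its proper quotients, however, are easy to describe.

\begin{proposition}
\label{quotient}
Let $f\in A$ be nonzero, and let $T$ be the real part of the finite-dimensional
algebra $\prod_{x\in V-S}\O_{V,x}/(f)$. Then the restriction map
$A/fA\to B/fB\times T$ is bijective.
\end{proposition}

\begin{proof}
By Theorem \ref{cousin}, the sequence $0\to A\to B\oplus H\to F\to 0$ is exact.
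Multiplication by $f$ is injective on $F$, so the sequence
$$
0\lra A/fA\lra B/fB\oplus H/fH\lra F/fF\lra 0
$$
is exact as well. Interpolation of jets shows that $H/fH$ is the real part of
$\prod_{x\in V}\O_{V,x}/(f)$. In other words, $H/fH=F/fF\times T$, and the
assertion follows.
\end{proof}

\begin{theorem}
\label{noetherian}
The ring $A$ is a noetherian normal domain, and it is dense in $B$. If there are
no vertical curves, then $A$ is regular of dimension two, and its maximal ideals
correspond to the closed points of $C$ and the orbits of conjugation on $V-S$.
\end{theorem}

\begin{proof}
Density is part of Corollary \ref{interpolation}. A fraction that is integral
over $A$ is regular on $\foX$ and holomorphic near $V$, because both are normal.
So $A$ is normal.

Next, we check that $B$ is noetherian. Let $Z$ be as in Section
\ref{cousin section}. The sheaf $\O_Z(-Z)$ is ample, since its restriction to
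each $C_i$ is. Hence
$$
G=\bigoplus_{m\geq 0}H^0(Z,\O_Z(-mZ))
$$
is a finitely generated $\ZZ$-algebra whose graded pieces are finitely generated
groups. By Lemma \ref{lifting}, its subring $\bigoplus B(-mZ)/B(-(m+1)Z)$ agrees
with $G$ in large degrees. So $G$ is finite over this subring, which is
therefore noetherian by the Artin--Tate lemma. A complete separated filtered
ring with noetherian associated graded ring is noetherian (\cite{Bourbaki},
Chapter III, \S2). This applies to $B$. Now Proposition \ref{quotient} shows
that $A/fA$ is noetherian for each $f\neq 0$. Thus each nonzero ideal of $A$ is
finitely generated.

Suppose that there are no vertical curves. Then $C$ is affine, so $\foX=\Spf B$,
and $B$ is regular with all maximal ideals of height two. By Corollary
\ref{interpolation}, the points in the statement define pairwise distinct
maximal ideals of $A$. Conversely, let $\mathfrak{m}\subset A$ be a maximal
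ideal, and pick a nonzero $f\in\mathfrak{m}$. Proposition \ref{quotient} shows
that $\mathfrak{m}$ comes from one of these points. Applied to the powers of
$f$, it also shows that the completion of $A_\mathfrak{m}$ is either the
completion of $B$ at a maximal ideal, or one of $\RR[[z]]$ and $\CC[[z]]$. So
$A$ is regular of dimension two.
\end{proof}

Without vertical curves, the surface $\shV$ also has the same vector bundles as
the affine scheme $\Spec A$.

\begin{theorem}
\label{bundles}
Suppose that there are no vertical curves. Then taking global sections is an
equivalence between vector bundles on $\shV$ and finitely generated projective
$A$-modules. Moreover, $\Pic(A)$ is annihilated by $4n$, where $n$ is the order
of the finite group $\Pic(C)$.
\end{theorem}

\begin{proof}
Let $E$ be a vector bundle. Since $\foX$ is affine, Corollary
\ref{interpolation} yields finitely many global sections that generate
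$\shE|_C$. By Nakayama's lemma they generate $\shE$. They also generate $E^\an$
along $S$, hence outside a finite subset of $V-S$. Adding further sections by
the same corollary, we get a surjection $\O^N\to E$. Let $E'$ be its kernel. The
surjection has a splitting on $\foX$ and a real splitting near $V$, and their
difference lies in $(E^\vee\otimes E')_F$. By Theorem \ref{cousin}, we can
correct the two splittings so that they agree. So the vector bundles are
precisely the images of idempotent matrices over $A$, which proves the
equivalence.

For the second assertion, I claim that
\begin{equation}
\label{multiplicative}
\exp(F)\subset B^\times\cdot\exp(H).
\end{equation}
After multiplication by an element of $\exp(H)$, a given element of $\exp(F)$
becomes some $u_k\in 1+F(-D_k)$ with $k\geq\max(k_0,\ell)$. Write
$u_k-1=b_k+h_k$ as in Proposition \ref{splitting}. Since $D_k\geq C$, the
element $1+b_k$ is a unit in $B$, and
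$$
u_{k+1}=u_k(1+b_k)^{-1}\exp(-h_k)\in 1+F(-2D_k)\subset 1+F(-D_{k+1}).
$$
Iterate this. The product $\prod(1+b_l)$ converges in $B^\times$, and the sum
$\sum h_l$ converges uniformly on $W^\circ$. This proves the claim.

Now let $L$ be a line bundle. Since $\Pic(B)=\Pic(C)$, the power $L^n$ is
trivial on $\foX$. The product of a nowhere vanishing section of $L^\an$ with
its conjugate is a real trivialization of $L^2$ near $V$. So $L^{2n}$ is glued
from trivial bundles by some $u\in F^\times$. The ring $F$ is a product of
copies of $\RR[[z]]$ and $\CC[[z]]$, hence $u^2\in\exp(F)$. By
(\ref{multiplicative}), the bundle $L^{4n}$ is trivial.
\end{proof}

In particular, $4nC$ is then the divisor of a regular function, which has no
further zeros on $\foX$ or on $V$.

Finally, consider a \emph{smooth} formal-analytic arithmetic surface over the
integers $\O_K$ of a number field, in the sense of \cite{BC}, Chapter 6. Here
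$\foX$ is smooth over $\O_K$, the curve $C$ is a single section $P$, and $V$ is
the disjoint union of connected surfaces $V_\sigma$, one for each embedding
$\sigma:K\to\CC$. The metric that we put on the normal bundle $\overline{N}_P$
is the capacitary metric, so $P\cdot P=\adeg\overline{N}_P$. Theorems
\ref{criterion}, \ref{volume} and \ref{noetherian} give the conjecture of Bost
and Charles in the following form.

\begin{corollary}
Let $\shV$ be a smooth formal-analytic arithmetic surface over $\O_K$. If
$\adeg\overline{N}_P<0$, then its ring of regular functions is a regular
noetherian domain of dimension two with the cardinality of the continuum, and
the functions with $\|f\|\leq 1$ have
$$
\exp\bigl(-\tfrac{1}{2}m^2\,\adeg\overline{N}_P+o(m^2)\bigr)
$$
different restrictions to $mP$. If $\adeg\overline{N}_P\geq 0$, the ring is
countable.
\end{corollary}

\begin{remark}
\label{goodman}
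Conjecture 1 of \cite{Goodman} concerns a connected surface $V$ and a real
holomorphic function $\phi$ that vanishes at the marked point, with leading jet
of capacitary norm less than one. It predicts a monic polynomial $p\in\RR[X]$
with $\inf_V|p(1/\phi)|>1$. This fails for $\phi(z)=z/2+3z^2$ on the closed unit
disc. By Rouch\'e's theorem, $1/\phi$ assumes each value of modulus at least
$1/2$. So the roots of $p$ would have modulus less than $1/2$, which forces
$|p(1/2)|\leq 1$.
\end{remark}

\begin{question}
If $\adeg\overline{N}_P=0$, the ring of regular functions is a union of finitely
generated rings, one for each enlargement of $V$. Is it finitely generated?
\end{question}

%===========================================================
\end{document}
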